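\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Av}{Av}

\title{Time-Space Lower Bounds for Quantum Collision Finding\\ and Element Distinctness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a quantum algorithm that finds a collision in a random function with range size $N$, using $T$ queries and $S$ qubits of memory, must satisfy $T^5S^3=\Omega(N^2)$. For element distinctness on $n$ items we show $T^5S^3=\Omega(n^4)$. With polylogarithmic memory, the two problems thus need $\tilde\Omega(N^{2/5})$ and $\tilde\Omega(n^{4/5})$ queries, so their optimal query complexities $N^{1/3}$ and $n^{2/3}$ cannot be attained in small space. To our knowledge, these are the first time-space tradeoffs for either problem that hold for all quantum algorithms. The proof has parallels with the epoch, cache and sampling method from dynamic cell probe lower bounds.
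\end{abstract}

\section{Introduction}
Finding two equal entries in a list is a basic problem in quantum algorithms, and it governs the generic security of hash functions. Brassard, H{\o}yer and Tapp~\cite{BHT} find a collision in a function with range size $N$ using $O(N^{1/3})$ queries. Ambainis~\cite{Amb07} decides whether $n$ items are distinct using $O(n^{2/3})$ queries. Both bounds are optimal~\cite{AS,Zha15}, but both algorithms store about as many values as they query. With only $S$ qubits, they need $\tilde O(\sqrt{N/S})$ and $\tilde O(n/\sqrt S)$ queries, so the speedup disappears when memory is small.

Much less is known about whether this memory is needed. Aaronson~\cite[Problem 3]{Aar21} lists the tradeoff between queries and memory for these two problems among the open problems of quantum query complexity. To our knowledge, it was open whether logarithmically many qubits suffice to attain the optimal number of queries. We show that they do not.

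\begin{theorem}
\label{thm:collision}
Let $x$ be uniform in $[N]^n$. A quantum algorithm with $T\ge1$ queries and space $S$ outputs a pair $a\ne b$ with $x_a=x_b$ with probability $O(S^{3/2}T^{5/2}/N)$. In particular, constant success probability requires
\[
T=\Omega\left(N^{2/5}/S^{3/5}\right).
\]
\end{theorem}

\begin{theorem}
\label{thm:ed}
Let $N\ge n^2$. A quantum algorithm with $T$ queries and space $S$ that decides, with error at most $1/3$, whether the entries of $x\in[N]^n$ are distinct must satisfy
\[
T=\Omega\left(n^{4/5}/S^{3/5}\right).
\]
\end{theorem}

Theorem~\ref{thm:collision} holds for every domain size $n$. The theorems imply that a query-optimal algorithm needs space $\Omega(N^{1/9})$ for collision finding and $\Omega(n^{2/9})$ for element distinctness.

The closest earlier result is by Magniez and Zur~\cite{MZ}, who prove tight tradeoffs for both problems for algorithms that satisfy a label symmetry assumption. We make no assumption on the algorithm. For general algorithms, Hamoudi and Magniez~\cite{HM} prove that finding $K$ collisions requires $T^3S=\Omega(K^3N)$. For a single collision, this does not improve on the query lower bound.

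Our bounds settle that a polynomial tradeoff exists, but they do not determine the optimal one. The known algorithms achieve $T^2S=\tilde O(N)$ and $T^2S=\tilde O(n^2)$, and closing this gap remains open.

We next describe the model and the earlier techniques, and then outline the proof.

\subsection{Lower Bounds in the Quantum Query Model}
\label{sec:model}
We identify $[N]$ with the integers modulo $N$, and assume $n,N\ge2$. An algorithm with space $S$ has a memory $\cH$ of dimension $d\le2^S$, consisting of an index register, a value register and a work register. In particular, $n\le2^S$. A query applies the unitary
\[
O_x|i,u,z\rangle=|i,u+x_i,z\rangle .
\]
Between queries, the algorithm applies arbitrary quantum channels to $\cH$ that do not depend on $x$. It may therefore measure, reset qubits and toss coins, and all computation is free. Any classical memory that depends on $x$ counts towards $S$. This includes, for example, the classical table in the algorithm of Chailloux, Naya-Plasencia and Schrottenloher~\cite{CNS}.

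\paragraph{Previous Techniques for Query Lower Bounds.}
The hybrid argument~\cite{BBBV}, the polynomial method~\cite{BBCMW} and the adversary method~\cite{Amb02} bound the progress of one query regardless of the memory size. So does Zhandry's compressed oracle~\cite{Zha19}, which describes an algorithm by a superposition of databases of queried values. After $t$ queries a database has at most $t$ entries, and the next query creates a collision with amplitude $O(\sqrt{t/N})$. This gives success probability $O(T^3/N)$. One would like to replace $t$ by $S$, but small memory does not imply a small database. An algorithm that keeps only the sum of $t$ values has all of them in its database.

\paragraph{Previous Techniques for Time-Space Tradeoffs.}
The standard approach is due to Borodin and Cook~\cite{BC}, with quantum versions in~\cite{KSW,HM}. It cuts the computation into blocks and shows that no block produces much more than $S$ correct outputs. This says nothing about problems with one short output. A related line of work bounds what an algorithm can do with $S$ bits or qubits of advice about a random input~\cite{NABT,CGLQ}. Our Lemma~\ref{lem:sens} is a statement of this kind.

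\paragraph{Epochs, Caches and Sampling.}
Dynamic data structures for decision problems also have a single output bit. Larsen and Yu~\cite{LY} prove a lower bound for dynamic reachability by the following plan, which builds on~\cite{FS,PTW,LWY}. They cut time into epochs, and view one epoch as a static object with a \emph{pre-initialized memory} and a small \emph{cache} that may depend arbitrarily on the input. They measure progress with weights of mean zero, so that a rare answer can be analyzed. They then pass to a random sample of the memory, and relate the sample to the real computation by the Peak-to-Average lemma of Larsen, Weinstein and Yu~\cite{LWY}, which rests on Chebyshev polynomials. Finally, a high moment pays for conditioning on the cache and the sample.

Our proof has parallels with this plan, although their lemmas do not apply to quantum queries.

\subsection{Technical Barriers Overcome}
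The first barrier is the choice of a progress measure. We write one random value $w$ into two positions $a$ and $b$, and take the second difference of the state. Like the weights of~\cite{LY}, this statistic is centered: it vanishes on anything that depends on only one of the two positions. We call its squared norm, summed over $a$ and $b$, the \emph{collision weight}. We cut the algorithm into epochs of $r$ queries, and the memory at the start of an epoch is its cache. With unlimited memory, an epoch can run Grover search for all $T$ earlier values and contribute weight $Tr^2$. We show that it contributes only $O(SrT+S^2r^3)$.

The second barrier is that an epoch can read old positions again. If the cache holds the sum of $r$ values, the epoch can recover any one of them by reading the others. We therefore sample a sparse set $M$ of positions, treat the rest of the input as pre-initialized, and average the epoch over the values in $M$. The averaged epoch can learn about these values only from the cache, and a matrix potential shows that the cache singles out only $O(S)$ of them. The real epoch corresponds to sampling rate zero. We reach it by polynomial extrapolation, which takes the place of the Peak-to-Average lemma.

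The third barrier is that small memory suffices to search for many values at once, for example for all values with a given hash. We must show that any set of values for which an epoch searches quickly is sparse, even when the set depends on the whole input and on the cache. We do so by bounding derivatives of high order in a norm that controls all such sets simultaneously.

\section{Epochs with a Cache}
\label{sec:epochs}
We replace each channel by an isometry $V_t:\cH\to\cH\otimes\cE_t$ into a fresh finite-dimensional environment that is never touched again. The state after $t$ queries is then a unit vector
\[
\psi_t(x)=V_tO_x\psi_{t-1}(x),
\]
where $\psi_0$ does not depend on $x$. The output is obtained by a projective measurement of $\psi_T(x)$. Operators defined on $\cH$ act as the identity on earlier environments. We write $\Pi_i$ for the projection onto index $i$. The query $O_x$ commutes with $\Pi_i$, and on the range of $\Pi_i$ it is a unitary that depends only on $x_i$.

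An \emph{$r$-epoch} is a product $U(x)$ of at most $r$ consecutive steps $V_tO_x$. It is an isometry whose domain $\cH$ has dimension $d\le 2^S$.

\paragraph{Components and Degree.}
Unless stated otherwise, $x\in[N]^n$ and $w,w_1,w_2,\dots\in[N]$ are uniform and independent. For a vector- or operator-valued function $F$ of $x$, let $\Av_MF$ be its average over the coordinates in $M\subseteq[n]$. The Efron--Stein components of $F$ are
\[
F^K=\prod_{a\in K}(I-\Av_a)\prod_{a\notin K}\Av_a\,F,\qquad K\subseteq[n].
\]
They are orthogonal and sum to $F$. The component $F^K$ depends only on the coordinates in $K$, and has mean zero in each of them. The pairs $(K,x_K)$ correspond to the databases of~\cite{Zha19}.

We say that $F$ has degree at most $r$ if $F^K=0$ whenever $|K|>r$. Since $O_x$ is a sum of functions of one coordinate each, an $r$-epoch has degree at most $r$, and $\psi_t$ has degree at most $t$.

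The operator $L=\sum_a(I-\Av_a)$ multiplies $F^K$ by $|K|$. For $s\ge0$,
\begin{equation}
\label{eq:sample}
e^{-sL}=\prod_a\left(e^{-s}I+(1-e^{-s})\Av_a\right)=\E_M[\Av_M],
\end{equation}
where $M$ contains each position independently with probability $1-e^{-s}$.

\paragraph{Matrix Inequalities.}
We write $\|X\|$ for the operator norm, $\|X\|_\HS$ for the Hilbert--Schmidt norm, and $|X|^2=X^\dagger X$. If $X$ has domain $\cH$, then $\|X\|\le\|X\|_\HS\le\sqrt d\,\|X\|$. For a random $X$ we have $|\E X|^2\preceq\E|X|^2$. We also use two standard results.
\begin{itemize}
\item For Hermitian $X$ and $Y$, the Golden--Thompson inequality states that $\tr e^{X+Y}\le\tr(e^Xe^Y)$. If $Y\succeq0$, then also $\tr e^{X+Y}\ge\tr e^X$. See~\cite{Bha}.
\item If $X_1,\dots,X_n$ are independent positive semidefinite $d\times d$ matrices with $\|X_a\|\le\Lambda$, the matrix Chernoff bound~\cite[Theorem 5.1.1]{Tro} gives
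\begin{equation}
\label{eq:chernoff}
\E\Big\|\sum_aX_a\Big\|\le(e-1)\Big\|\sum_a\E X_a\Big\|+\Lambda\ln d .
\end{equation}
\end{itemize}

\subsection{Extrapolation}
The next lemma recovers the behavior of a function at sampling rate zero from its behavior at positive rates. Its error term involves only derivatives of order at least $3S$. In our applications these are small enough to absorb the dimension of the cache.

\begin{lemma}
\label{lem:extra}
Let $S,r\ge1$ be integers. Let $f(s)=\sum_{k\ge0}c_ks^k/k!$ be an everywhere convergent series with values in a finite-dimensional normed space, and put $\rho=\sum_{k\ge3S}\|c_k\|/(8r)^k$. Then
\begin{align*}
\text{\textup{(a)}}\qquad\|c_1\|&\le144Sr\Big(\sup_{s\ge0}\|f(s)\|+\rho\Big),\\
\text{\textup{(b)}}\qquad\|c_0\|&\le2\Big(\sup_{s\ge1/(288Sr)}\|f(s)\|+\rho\Big).
\end{align*}
\end{lemma}

The lemma follows from Markov's inequality for polynomials, and we prove it in Section~\ref{sec:defer}. Polynomial inequalities with exponentially small error were earlier used against quantum advice and memory in~\cite{Aar05,KSW}.

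\section{Planted Collisions}
\label{sec:planted}
We now define the intermediate quantity from which both theorems follow.

\paragraph{Collision Weight.}
Given a value $w$, let $x^a$ be $x$ with entry $a$ replaced by $w$, and let $x^{ab}=(x^a)^b$. Put $\Delta_a^wF(x)=F(x^a)-F(x)$. We drop the superscript when only one value $w$ is involved. Thus
\[
\Delta_a\Delta_bF(x)=F(x^{ab})-F(x^a)-F(x^b)+F(x),
\]
and $\Delta_a\Delta_a=-\Delta_a$. For a vector-valued $\phi$, define nonnegative numbers $D_1$ and $D_2$ by
\[
D_1(\phi,x)^2=\sum_a\E_w\|\Delta_a\phi(x)\|^2,\qquad
D_2(\phi,x)^2=\sum_{a\ne b}\E_w\|\Delta_a\Delta_b\phi(x)\|^2 .
\]
Sums over $a\ne b$ are over ordered pairs. The \emph{collision weight} of $\phi$ is $W(\phi)=\E_xD_2(\phi,x)^2$.

Expanding both sides verifies the following product rule, for any epoch $U$ and $a\ne b$:
\begin{equation}
\label{eq:product}
\begin{split}
\Delta_a\Delta_b(U\phi)(x)={}&U(x^{ab})\,\Delta_a\Delta_b\phi(x)+(\Delta_a\Delta_bU)(x)\,\phi(x)\\
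&+(\Delta_bU)(x^a)\,\Delta_a\phi(x)+(\Delta_aU)(x^b)\,\Delta_b\phi(x).
\end{split}
\end{equation}
The first term carries the old weight. The second accounts for collisions within the epoch. The last two account for collisions between the epoch and its past.

\paragraph{The Response of an Epoch.}
For an $r$-epoch $U$, let $G(x,w)$ be the operator
\[
G(x,w):\ u\mapsto\big((\Delta_bU)(x)\,u\big)_{b\in[n]} ,
\]
so that $|G(x,w)|^2=\sum_b|\Delta_bU(x)|^2$. It measures how strongly the epoch reacts to a new copy of $w$. The hybrid argument of~\cite{BBBV} gives
\begin{equation}
\label{eq:hybrid}
\|G(x,w)\|\le2r .
\end{equation}
Indeed, let $u_j$ be the state before the $j$'th query when the epoch runs on $x$ from a unit vector $u$. Replacing the queries one at a time gives $\|\Delta_bU(x)u\|\le2\sum_j\|\Pi_bu_j\|$. Since $\sum_b\|\Pi_bu_j\|^2=1$, the triangle inequality in $\ell_2$ gives~\eqref{eq:hybrid}.

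We also need the operators
\[
G_a(x,w)=G(x^a,w)-G(x,w),\qquad
H(x)=\sum_a\E_w|G_a(x,w)|^2=\sum_{a,b}\E_w|\Delta_a\Delta_bU(x)|^2 .
\]
The last sum includes the terms $a=b$. By~\eqref{eq:hybrid}, $\|G_a(x,w)\|\le4r$.

\paragraph{A Single Step.}
If $U$ is a single step, then $\Delta_a\Delta_bU=0$ for $a\ne b$. So~\eqref{eq:product} and~\eqref{eq:hybrid} give, for every $x$,
\begin{equation}
\label{eq:step}
D_2(U\phi,x)\le D_2(\phi,x)+4D_1(\phi,x).
\end{equation}
We have $\E_xD_1(\psi_t,x)^2=2\sum_K|K|\,\E\|\psi_t^K\|^2\le2t$. Summing~\eqref{eq:step} in $L_2$ over all steps therefore gives
\begin{equation}
\label{eq:cubic}
W(\psi_T)\le32T^3 .
\end{equation}
This is the usual bound for unlimited space.

\section{Planted Collisions to Collision Finding and Element Distinctness}
An algorithm for either problem must build up a large collision weight.

\begin{theorem}
\label{thm:reduction}
Let $\psi=\psi_T$ be the final state of an algorithm.
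\begin{enumerate}
\item On a uniform input, the algorithm outputs a collision with probability at most $(\sqrt{W(\psi)}+3)^2/N$.
\item If $N\ge n^2$ and the algorithm decides element distinctness with error at most $1/100$, then $W(\psi)\ge n(n-1)/16$.
\end{enumerate}
\end{theorem}

\begin{proof}
For the first part, let $P_{ab}$ be the projection onto output $(a,b)$. Conditioned on $x_a=x_b$, the input is distributed as $x^{ab}$. The success probability is thus
\[
\frac1N\sum_{a\ne b}\E\|P_{ab}\psi(x^{ab})\|^2 .
\]
Write $\psi(x^{ab})=\Delta_a\Delta_b\psi(x)+\psi(x^a)+\psi(x^b)-\psi(x)$. For fixed $a$ and $b$, each of $x^a$, $x^b$ and $x$ is uniform, and $\sum_{a\ne b}\E\|P_{ab}\psi(x)\|^2\le1$. The triangle inequality gives the claim.

For the second part, the values $x_1,\dots,x_n,w$ are all distinct with probability at least $1-n(n+1)/(2N)\ge1/4$. In that case $x$, $x^a$ and $x^b$ have no collision, while $x^{ab}$ has one. Projecting onto the output ``collision'' gives $\|\Delta_a\Delta_b\psi(x)\|\ge\sqrt{0.99}-3\sqrt{0.01}\ge1/2$ for all $a\ne b$.
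\end{proof}

Our main technical result improves~\eqref{eq:cubic} when the space is small.

\begin{theorem}
\label{thm:weight}
Every algorithm with $T$ queries and space $S$ has $W(\psi_T)=O(S^{3/2}T^{5/2})$.
\end{theorem}

Theorem~\ref{thm:collision} is immediate from Theorem~\ref{thm:weight} and the first part of Theorem~\ref{thm:reduction}. For Theorem~\ref{thm:ed}, we first reduce the error to $1/100$ by a majority vote over a constant number of runs. This takes $O(T)$ queries and space $S+O(1)$. The second part of Theorem~\ref{thm:reduction} then gives $S^{3/2}T^{5/2}=\Omega(n^2)$, as required.

Both theorems remain true if the algorithm has free access to a read-only random string of any length. Its final state is then a weighted direct sum over the strings. The collision weight of this sum is the average of the individual collision weights, and Theorem~\ref{thm:weight} bounds each of them.

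\section{Upper Bound on the Collision Weight}
We derive Theorem~\ref{thm:weight} from two lemmas, one for each kind of new term in~\eqref{eq:product}.

\begin{lemma}
\label{lem:within}
Every $r$-epoch satisfies $\E_x\|H(x)\|=O(Sr^3)$.
\end{lemma}

\begin{lemma}
\label{lem:across}
Let $r\le T\le n$ and $t\le T$. Every $r$-epoch satisfies
\[
\sum_a\E_{x,w}\|G(x^a,w)\,\Delta_a\psi_t(x)\|^2=O(SrT+S^2r^3).
\]
\end{lemma}

We first show how they imply Theorem~\ref{thm:weight}. If $S>T$, the theorem follows from~\eqref{eq:cubic}. If $T>n$, it follows from $W(\psi_T)\le16n^2$. So assume $S\le T\le n$, and put $r=\lceil\sqrt{T/S}\rceil$. Then $r\le T$ and $Sr^2\le4T$.

Cut the algorithm into at most $2T/r$ consecutive $r$-epochs. For an epoch $U$ that starts at time $t$, apply the triangle inequality to~\eqref{eq:product} with $\phi=\psi_t$. The first term has norm $\sqrt{W(\psi_t)}$, because $U(x^{ab})$ is an isometry. The second has squared norm at most $\E\|H(x)\|$. The squared norm of each of the last two is at most the sum in Lemma~\ref{lem:across}. Hence
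\[
\sqrt{W(U\psi_t)}\le\sqrt{W(\psi_t)}+O\big(\sqrt{SrT+S^2r^3}\big)=\sqrt{W(\psi_t)}+O\big(\sqrt{SrT}\big).
\]
Since $W(\psi_0)=0$, we conclude that
\[
W(\psi_T)=O\big((T/r)^2\cdot SrT\big)=O(S^{3/2}T^{5/2}).
\]
It remains to prove the two lemmas. Both rely on a bound on $G$ for typical values $w$, which we establish first.

\subsection{Sensitivity of One Epoch}
The bound~\eqref{eq:hybrid} can be tight when the cache holds $w$. We show that for a typical input, no state of the cache makes the response large for many values $w$.

\begin{lemma}
\label{lem:sens}
For every $r$-epoch there is a function $\rho\ge0$ with $\E_x\rho(x)\le2\cdot4^{-S}$ such that, for every $x$ and every density matrix $\sigma$ on $\cH$,
\[
\Big(\E_w\Big[\big(\tr(\sigma|G(x,w)|^2)\big)^2\Big]\Big)^{1/2}\le\Gamma(x):=288Sr\,(1+\rho(x)).
\]
\end{lemma}

The proof uses a bound on high derivatives. Put $\nabla_w=\sum_b\Delta_b^w$, and for a vector-valued $\phi$ define
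\[
\alpha_k(\phi)=\Big(\E_{x,w_1,\dots,w_k}\|\nabla_{w_1}\cdots\nabla_{w_k}\phi(x)\|^2\Big)^{1/2}.
\]
The case $k=1$ of the next lemma is a counting argument in the spirit of the adversary method~\cite{Amb02}.

\begin{lemma}
\label{lem:deriv}
If $U$ is an $r$-epoch and $u\in\cH$ is a fixed unit vector, then $\alpha_k(Uu)\le(4r)^k$ for all $k\ge0$.
\end{lemma}

\begin{proof}
The constant function $u$ has $\alpha_0=1$ and $\alpha_k=0$ for $k\ge1$. An isometry that does not depend on $x$ preserves every $\alpha_k$. By induction and the binomial theorem, it suffices to show that a query satisfies
\begin{equation}
\label{eq:leibniz}
\alpha_k(O\phi)\le\sum_{j=0}^k\binom kj4^j\alpha_{k-j}(\phi),
\end{equation}
where $O\phi$ is the function $x\mapsto O_x\phi(x)$. We have $\alpha_k(\phi)^2=\sum_b\alpha_k(\Pi_b\phi)^2$, and $O_x$ commutes with $\Pi_b$. By the triangle inequality in $\ell_2$, we may therefore assume that $\phi$ takes values in the range of a single $\Pi_b$.

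Let $\nabla'_w=\nabla_w-\Delta_b^w$, and define $\alpha'_k$ with $\nabla'$ in place of $\nabla$. The operator $\nabla'_w$ does not involve coordinate $b$. It thus commutes with every $\Delta_b^{w'}$, and with the query on the range of $\Pi_b$. In particular, $\alpha'_k(O\phi)=\alpha'_k(\phi)$.

The product $\nabla_{w_1}\cdots\nabla_{w_k}$ expands into one term for each $J\subseteq\{1,\dots,k\}$. That term has the factors $\Delta_b^{w_i}$, $i\in J$, on the left, and the factors $\nabla'_{w_i}$, $i\notin J$, on the right. Each factor $\Delta_b^{w_i}$ uses a fresh uniform value, so it at most doubles the $L_2$ norm. Hence, for every function,
\[
\alpha_k\le\sum_j\binom kj2^j\alpha'_{k-j}.
\]

The product $\nabla'_{w_1}\cdots\nabla'_{w_k}$ has a signed expansion of the same form, with factors $\nabla_{w_i}$ on the right. This follows by induction on $k$: if $X$ is a product of operators $\Delta_b^{w_i}$ and $Y$ is any operator, then
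\[
\nabla'_wXY=X\nabla'_wY=X\nabla_wY-X\Delta_b^wY .
\]
Hence also $\alpha'_k\le\sum_j\binom kj2^j\alpha_{k-j}$. Applying the first inequality to $O\phi$ and the second to $\phi$ gives~\eqref{eq:leibniz}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sens}]
Define
\[
\tau_k(x)=\Big(\E_{w_1,\dots,w_k}\|\nabla_{w_1}\cdots\nabla_{w_k}U(x)\|_\HS^2\Big)^{1/2},\qquad
\rho(x)=\sum_{k\ge3S}\frac{\tau_k(x)}{(8r)^k}.
\]
Applying Lemma~\ref{lem:deriv} to an orthonormal basis of $\cH$ gives $\E\tau_k^2\le d\,(4r)^{2k}$. Thus $\E\rho\le\sqrt d\cdot2^{1-3S}\le2\cdot4^{-S}$.

Now fix $x$, and let $g:[N]\to[0,\infty)$ be any function with $\E_wg(w)^2\le1$. The operator $\cL=\E_w[g(w)\nabla_w]$ generates the continuous-time Markov chain in which each coordinate jumps to the value $w$ at rate $g(w)/N$. So for $s\ge0$, the operator
\[
f(s)=(e^{s\cL}U)(x)
\]
is an average of isometries, and $\|f(s)\|\le1$. The derivatives of $f$ at zero are
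\[
c_k=\E_{w_1,\dots,w_k}\big[g(w_1)\cdots g(w_k)\,\nabla_{w_1}\cdots\nabla_{w_k}U(x)\big].
\]
By Cauchy--Schwarz, $\|c_k\|\le\tau_k(x)$ for every choice of $g$. Lemma~\ref{lem:extra}(a) now gives $\|c_1\|\le\Gamma(x)/2$.

Since $U(x)$ and $U(x^b)$ are isometries,
\[
|\Delta_bU(x)|^2=-\big(\Delta_bU(x)\big)^\dagger U(x)-U(x)^\dagger\Delta_bU(x).
\]
Summing over $b$ and averaging against $g$ yields
\[
\E_w\big[g(w)|G(x,w)|^2\big]=-c_1^\dagger U(x)-U(x)^\dagger c_1,
\]
which has norm at most $\Gamma(x)$. The lemma follows by taking the trace against $\sigma$ and choosing $g(w)$ proportional to $\tr(\sigma|G(x,w)|^2)$.
\end{proof}

\subsection{Collisions Within One Epoch}
\begin{proof}[Proof of Lemma~\ref{lem:within}]
Let $U$ have $\ell\le r$ steps. Let $U_j$ consist of the first $j$ of them, and let $\Gamma_j$ be the function that Lemma~\ref{lem:sens} gives for the $r$-epoch $U_j$. Fix $x$ and a unit vector $u\in\cH$. Taking $\sigma=uu^\dagger$ and bounding the first moment by the second gives $D_1(U_ju,x)^2\le\Gamma_j(x)$. By~\eqref{eq:step} and Cauchy--Schwarz,
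\[
\langle u,H(x)u\rangle=D_2(Uu,x)^2+D_1(Uu,x)^2\le16r\sum_{j<\ell}\Gamma_j(x)+\Gamma_\ell(x).
\]
The right side does not depend on $u$, so it bounds $\|H(x)\|$. Each $\Gamma_j$ has expectation $O(Sr)$, and the lemma follows.
\end{proof}

\subsection{Collisions Between an Epoch and Its Past}
We begin with the case in which the response does not depend on the positions under study. Think of $A_w$ below as a test for whether the cache is prepared to search for $w$. The lemma says that the cache can be prepared for $O(S)$ of the earlier values. Beyond that, each query gains only what a random value would give.

\begin{lemma}
\label{lem:cache}
Fix $M\subseteq[n]$ and the entries of $x$ outside $M$. Let $A_w$, $w\in[N]$, be fixed positive semidefinite operators on $\cH$, and let $\Lambda,\gamma>0$. Assume that $\|A_w\|\le\Lambda$ for all $w$, and that $\E_w[(\tr(\sigma A_w))^2]\le\gamma^2$ for every density matrix $\sigma$. Then
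\[
\sum_{a\in M}\E_{x_M,w}\big\langle\Delta_a\psi_t(x),A_w\,\Delta_a\psi_t(x)\big\rangle\le3\Lambda S+48\gamma Q,
\]
where $Q=\sum_{j<t}\sum_{a\in M}\E_{x_M}\|\Pi_a\psi_j(x)\|^2$.
\end{lemma}

\begin{proof}
In this proof, all functions and their components are taken in the variables $x_M$ only. Write $\psi=\psi_t$, and put $B_v=A_v+\E_wA_w$, so that $0\preceq B_v\preceq2\Lambda I$.

Let $\chi_a=(I-\Av_a)\psi=\sum_{K\ni a}\psi^K$. Then $\Delta_a\psi(x)=\chi_a(x^a)-\chi_a(x)$. The pair $(x^a,w)$ is distributed as $(x,x_a)$. Hence
\[
\E\langle\Delta_a\psi,A_w\Delta_a\psi\rangle\le2\E\langle\chi_a,B_{x_a}\chi_a\rangle=2\sum_{K\ni a}\E\langle\psi^K,B_{x_a}\psi^K\rangle .
\]
The cross terms vanish because two distinct sets that contain $a$ differ in a coordinate other than $a$.

We use the soft maximum eigenvalue, familiar from matrix concentration~\cite{AW}, as a potential. Define
\[
\Phi(K,x)=2\Lambda\ln\tr\exp\Big(\frac1{2\Lambda}\sum_{a\in K}B_{x_a}\Big),\qquad
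\cP(\phi)=\sum_{K\subseteq M}\E\big[\Phi(K,x)\,\|\phi^K(x)\|^2\big].
\]
Since $\Phi(K,x)\ge\|\sum_{a\in K}B_{x_a}\|$, the sum in the lemma is at most $2\cP(\psi_t)$. Initially, $\cP(\psi_0)=2\Lambda\ln d$.

\paragraph{Adding One Value.}
Fix $J\subseteq M$, the values $x_J$, and $a\in M\setminus J$. Let $h(v)$ be the increase from $\Phi(J,x)$ to $\Phi(J\cup\{a\},x)$ when $x_a=v$. Put
\[
X=\frac1{2\Lambda}\sum_{c\in J}B_{x_c},\qquad\sigma=\frac{e^X}{\tr e^X}.
\]
We have $e^Y\preceq I+2Y$ whenever $0\preceq Y\preceq I$. Together with Golden--Thompson, this gives
\[
0\le h(v)\le2\Lambda\ln\tr\big(\sigma e^{B_v/(2\Lambda)}\big)\le2\tr(\sigma B_v).
\]
As $\sigma$ does not depend on $v$, we get $(\E_vh(v)^2)^{1/2}\le4\gamma$.

\paragraph{Making One Query.}
The isometries $V_j$ do not change $\cP$. Moreover, $\cP(\phi)=\sum_a\cP(\Pi_a\phi)$, so we may analyze a query separately on each $\phi=\Pi_a\psi_j$. If $a\notin M$, the query acts as a fixed unitary and $\cP(\phi)$ does not change.

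Let $a\in M$. Fix $J\subseteq M\setminus\{a\}$ and $x_J$, and let $f(v)$ be the value of $\phi^J+\phi^{J\cup\{a\}}$ at $x_a=v$. Then $\phi^J$ equals $\bar f=\E_vf(v)$, and $\phi^{J\cup\{a\}}$ equals $f(v)-\bar f$. These two components contribute
\[
\E_v\big[(\Phi(J,x)+h(v))\,\|f(v)\|^2\big]+\E_v\big[h(v)\big(\|\bar f\|^2-2\operatorname{Re}\langle f(v),\bar f\rangle\big)\big]
\]
to $\cP(\phi)$. On the range of $\Pi_a$, the query commutes with $\Av_c$ for all $c\ne a$. It therefore multiplies $f(v)$ by a unitary that depends on $v$, which preserves the first expectation. By Cauchy--Schwarz, the second expectation has absolute value at most $3\cdot4\gamma\cdot\E_v\|f(v)\|^2$, both before and after the query.

Averaging over $x_J$ and summing over $J$ shows that the query increases $\cP(\phi)$ by at most $24\gamma\,\E\|\phi\|^2$. Summing over $a\in M$ and over all queries gives $\cP(\psi_t)\le2\Lambda\ln d+24\gamma Q$. The lemma follows since $4\ln d\le3S$.
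\end{proof}

We now reduce the general case to Lemma~\ref{lem:cache} by sampling.

\begin{proof}[Proof of Lemma~\ref{lem:across}]
Write $\psi=\psi_t$, and recall that $r\le n\le d\le2^S$. For fixed $a$ and $w$, put $F_{a,w}(x)=G(x^a,w)$. This function has degree at most $r$, has norm at most $2r$, and does not depend on $x_a$. Define the vector
\[
Z(s)=\Big((e^{-sL}F_{a,w})(x)\,\Delta_a^w\psi(x)\Big)_{a,x,w},
\]
whose squared norm is obtained by summing over $a$ and averaging over $x$ and $w$. Our goal is to bound $\|Z(0)\|^2$.

\paragraph{Extrapolation.}
Let $c_k$ be the $k$'th derivative of $Z$ at zero. Since $\|\Delta_a\psi(x)\|\le2$, the degree bound gives
\[
\|c_k\|^2\le4\sum_a\E_{x,w}\|L^kF_{a,w}(x)\|_\HS^2\le16\,n\,d\,r^{2k+2}.
\]
Hence $\sum_{k\ge3S}\|c_k\|/(8r)^k\le8r\sqrt{nd}\cdot8^{-3S}\le1$. By Lemma~\ref{lem:extra}(b), it suffices to prove that
\begin{equation}
\label{eq:goal}
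\|Z(s)\|^2=O(SrT+S^2r^3)\qquad\text{for all }s\ge1/(288Sr).
\end{equation}

\paragraph{Sampling.}
Fix such an $s$, and put $\eps=1-e^{-s}\ge1/(576Sr)$. Let $M$ contain each position independently with probability $\eps$, independently of $x$ and $w$. Since $F_{a,w}$ does not depend on $x_a$, the function $\Av_MF_{a,w}$ is independent of the event $a\in M$. So~\eqref{eq:sample} and convexity give
\[
\|Z(s)\|^2\le\frac1\eps\,\E\sum_{a\in M}\big\|(\Av_MF_{a,w})(x)\,\Delta_a\psi(x)\big\|^2 .
\]
We split $(\Av_MF_{a,w})(x)=Y(w)+Y_a(w)$, where
\[
Y(w)=\big(\Av_MG(\cdot,w)\big)(x),\qquad Y_a(w)=\big(\Av_MG_a(\cdot,w)\big)(x).
\]
Both operators depend on $x$ only through the entries outside $M$. Thus $\|Z(s)\|^2\le(2/\eps)(R_1+R_2)$, with
\[
R_1=\E\sum_{a\in M}\|Y(w)\,\Delta_a\psi(x)\|^2,\qquad R_2=\E\sum_{a\in M}\|Y_a(w)\,\Delta_a\psi(x)\|^2 .
\]

\paragraph{Bounding $R_1$.}
Fix $M$ and the entries of $x$ outside $M$, and apply Lemma~\ref{lem:cache} with $A_w=|Y(w)|^2$. By~\eqref{eq:hybrid} we may take $\Lambda=4r^2$. We have $A_w\preceq\Av_M|G(\cdot,w)|^2$. By Lemma~\ref{lem:sens} and the triangle inequality in $L_2$, we may therefore take
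\[
\gamma=\Av_M\Gamma=288Sr\,(1+\Av_M\rho).
\]

Now average over $M$ and the entries outside $M$. The run of the algorithm is independent of $M$, so $\E Q=\eps t\le\eps T$. We also have $Q\le T$ always, and $\E\rho\le2\cdot4^{-S}\le2/(Sr)=O(\eps)$. Hence
\[
\E[\gamma Q]\le288Sr\,(\eps T+T\,\E\rho)=O(\eps SrT).
\]
We conclude that $R_1=O(Sr^2+\eps SrT)$.

\paragraph{Bounding $R_2$.}
Let $w_1,\dots,w_n$ be fresh uniform values. For $a\in M$, replacing $x$ by $x^a$ does not change $Y_a$, and $(x^a,w)$ is distributed as $(x,x_a)$. Splitting $\Delta_a\psi(x)=\psi(x^a)-\psi(x)$ therefore gives
\begin{align*}
R_2&\le2\,\E\sum_{a\in M}\|Y_a(x_a)\psi(x)\|^2+2\,\E\sum_{a\in M}\|Y_a(w_a)\psi(x)\|^2\\
&\le4\,\E\Big\|\sum_{a\in M}|Y_a(w_a)|^2\Big\|\\
&\le4\,\E\Big\|\sum_{a\in M}|G_a(x,w_a)|^2\Big\| .
\end{align*}
The second step uses that $\psi(x)$ is a unit vector, and that $(x_a)_{a\in M}$ and $(w_a)_{a\in M}$ have the same distribution given $M$ and the entries outside $M$. The third uses $|\E X|^2\preceq\E|X|^2$ and convexity of the norm.

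For fixed $x$, the matrices $1_{a\in M}\,|G_a(x,w_a)|^2$ are independent and have norm at most $16r^2$. Their expectations sum to $\eps H(x)$. By~\eqref{eq:chernoff} and Lemma~\ref{lem:within},
\[
R_2=O\big(\eps\,\E\|H(x)\|+Sr^2\big)=O(\eps Sr^3+Sr^2).
\]

Combining the two bounds and using $1/\eps=O(Sr)$, we obtain
\[
\|Z(s)\|^2=O\big(SrT+Sr^3+Sr^2/\eps\big)=O(SrT+S^2r^3).
\]
This is~\eqref{eq:goal}.
\end{proof}

\section{Deferred Proof of the Extrapolation Lemma}
\label{sec:defer}
Markov's inequality~\cite{BE} states that a real polynomial $p$ of degree at most $m$ satisfies
\[
\max_{[0,\ell]}|p'|\le\frac{2m^2}\ell\,\max_{[0,\ell]}|p| .
\]
The same holds for polynomials with values in a normed space, as one sees by composing with a real linear functional of norm one.

\begin{proof}[Proof of Lemma~\ref{lem:extra}]
Put $m=3S$ and $\ell=S/(8r)$, so that $2m^2/\ell=144Sr$. Let $p(s)=\sum_{k<m}c_ks^k/k!$. For $k\ge m$ and $0\le s\le\ell$,
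\[
\frac{s^k}{k!}\le\Big(\frac{e\ell}k\Big)^k\le\Big(\frac e{24r}\Big)^k\le(8r)^{-k}.
\]
Thus $\|f(s)-p(s)\|\le\rho$ on $[0,\ell]$. Let $\mu=\max_{[0,\ell]}\|p\|$. Markov's inequality gives $\|p'\|\le144Sr\,\mu$ on this interval. Part (a) follows because $c_1=p'(0)$ and $\mu\le\sup_{s\ge0}\|f(s)\|+\rho$.

For part (b), put $s_0=1/(288Sr)\le\ell$ and $\mu'=\max_{[s_0,\ell]}\|p\|$. For $0\le s\le s_0$,
\[
\|p(s)\|\le\|p(s_0)\|+s_0\cdot144Sr\,\mu\le\mu'+\mu/2 .
\]
The same bound holds trivially on $[s_0,\ell]$, so $\mu\le2\mu'$. Finally, $\|c_0\|=\|p(0)\|\le\mu$ and $\mu'\le\sup_{s\ge s_0}\|f(s)\|+\rho$.
\end{proof}

\end{document}
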